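\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\Hom}{Hom}
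\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pol}{pol}

\begin{document}
\title{A moduli space for étale $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separated, normal rigid analytic variety whose classical points are the semisimple $d$-dimensional $p$-adic representations of the Galois group of a $p$-adic field, and along which the residual representation varies. It is the good moduli space of the stack of étale $(\varphi,\Gamma)$-modules over the Robba ring, after removal of a set of higher rank points which we determine exactly. It contains all pseudodeformation spaces as open subspaces. It has finitely many irreducible components, and they are distinguished by the determinant.
\end{abstract}

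\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an extension of $\Q_p$ of finite degree $n$. The semisimple $d$-dimensional $p$-adic representations of $G_K$ are parametrized by Chenevier's rigid space of pseudocharacters $X_d^{\ps}$ (\cite{Che14}). This is an infinite disjoint union, indexed by the residual representation. It therefore misses the many families of $p$-adic Hodge theory in which the reduction is not constant, such as those obtained by varying an $\mathcal{L}$-invariant. These are families of $(\varphi,\Gamma)$-modules, and two stacks classify them: the formal stack $\X_d$ of Emerton and Gee (\cite{EG23}), and the stack $\XX_d$ of $(\varphi,\Gamma)$-modules over the Robba ring of Emerton, Gee and Hellmann (\cite{EGH22}). Porat's overconvergence theorem (\cite{Por22}) provides a map
\[
\pi_d:\X_d^{\rig}\rightarrow\XX_d .
\]
Its image $\XX_d^{\et}$ is an open substack, whose classical points are the Galois representations.

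In passing to these stacks one loses the moduli space. Outside of tori and $\GL_2(\Q_p)$, the stack $\X_d$ is not expected to have a nontrivial one (\cite[\S1.5]{EGH22}). On $\XX_d$ the trace of a Galois element has no meaning, and global functions see only the determinant and the Sen polynomial (\cite{LSW26,Mik26}).

\begin{question*}
Do étale $(\varphi,\Gamma)$-modules have a moduli space once $p$ is inverted? In other words, are the pieces of $X_d^{\ps}$ parts of a single variety?
\end{question*}

We show that the answer is yes. Call a morphism from a stack $\mathcal{Y}$ to a rigid space $M$ a \emph{good moduli space} if $M$ has an étale cover by affinoids $\Sp A$ with
\[
\mathcal{Y}\times_M\Sp A\cong[(\Spec B)^{\an}/H],
\]
where $H$ is a reductive group acting on a finite type $A$-algebra $B$ and $B^H=A$. We work with adic spaces over a sufficiently large finite extension $E$ of $\Q_p$. A geometric point of $\XX_d^{\et}$ with values in $(C,C^+)$ is an étale $(\varphi,\Gamma)$-module with coefficients in $C$ which has a lattice over $C^+$. Étale modules over $C$ form an abelian category (\S2.3), so such a point has a semisimplification.

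\begin{thm*}
Let $d\geq1$.
\begin{enumerate}
\item The geometric points of $\XX_d^{\et}$ whose semisimplification also has a lattice over $C^+$ form an open substack $\XX_d^{\circ}$. It contains all rank one points and all irreducible points. It has a good moduli space
\[
\sigma:\XX_d^{\circ}\rightarrow\M_d,
\]
which is a separated normal rigid space of pure dimension $1+d^2n$. Every morphism from $\XX_d^{\circ}$ to a separated rigid space factors uniquely through $\sigma$.
\item For every complete algebraically closed $C/E$, the set $\M_d(C)$ is the set of isomorphism classes of semisimple étale $(\varphi,\Gamma)$-modules of rank $d$ over $C$. The irreducible locus is a $\Gm$-gerbe over a smooth, dense, Zariski open subspace of $\M_d$.
\item There is a natural open immersion $X_d^{\ps}\rightarrow\M_d$, which is bijective on classical points.
\item Restricting the determinant to the group $\mu(K)$ of roots of unity of $K$ gives a bijection from the irreducible components of $\M_d$ to $\Hom(\mu(K),E^{\times})$.
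\item Any open substack of $\XX_d^{\et}$ which contains all rank one points and has a good moduli space lies in $\XX_d^{\circ}$. If $d\geq2$ then $\XX_d^{\circ}\neq\XX_d^{\et}$.
\end{enumerate}
\end{thm*}

There is no restriction on $p$, $K$ or $d$. By (3) and (4), the pseudodeformation spaces of different residual representations are analytic continuations of each other, as the residue discs of a connected curve are. Part (5) says that the domain of $\sigma$ cannot be enlarged. The obstruction is that an extension of two characters, twisted by unramified characters with parameters $x$ and $x^{-1}$, may have a lattice at a point where $|x|$ is infinitesimally smaller than $1$, although neither character does.

\subsection{Previous results}

For a fixed residual pseudocharacter, the relation between the stack of Galois representations and $X_d^{\ps}$ is due to Chenevier and Wang-Erickson (\cite{Che14,WE18}), and normality is due to Böckle, Iyengar and Pa\v{s}k\={u}nas (\cite{BIP23}). We use these results at classical points. For $\GL_2(\Q_p)$, a chain of projective lines parametrizing semisimple mod $p$ representations plays a central role in the work of Dotto, Emerton and Gee (\cite{DEG26}). Openness of étaleness in families goes back to Kedlaya--Liu and Hellmann (\cite{KL10,Hel16}).

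Mikami has recently proved that $\XX_d$ is a normal Artin stack of the expected dimension (\cite{Mik26}). This gives smooth charts, but does not address semisimplicity or the existence of quotients. Le, Strauch and Wang determine the connected components of $\X_d$ and $\X_d^{\rig}$ (\cite{LSW26}). Part (4) is a counterpart of their result, for which we give a direct proof. We know of no earlier construction, for $d\geq2$ and general $K$, of a moduli space in which the residual representation varies, even on the irreducible locus.

\subsection{The ideas of the proof}

As global invariants are not available, we build $\M_d$ from local quotients. Near a classical point these are supplied by $X_d^{\ps}$. The problem lies at the other points, where there is no Galois representation. Our method is to prove statements about Galois representations which are uniform over all classical points of a neighborhood.

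The first key step is a uniform version of Burnside's theorem: near an irreducible point, the image of the group algebra of $G_K$ contains a fixed multiple of the matrix algebra. If not, approximate subrepresentations would converge along an ultrafilter to a submodule. The bounds needed for convergence come from the contracting property of $\psi$, used in the manner of Colmez (\cite{Col10}).

We then describe a neighborhood of a semisimple point by representations of an Ext-quiver with convergent relations. Descriptions of this type are due to Toda for coherent sheaves, where the moduli space is already known to exist (\cite{Tod18}). Solving the deformation equation over a base on which the Ext groups are free is also the method of \cite{Mik26}. What we add is that, by the uniform bound, the group algebra has dense image in the quiver algebra on a polydisc of fixed radius. So the chart preserves subobjects and semisimplicity.

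The second key step is that isomorphism between members of two charts is an algebraic condition relative to their quotients. This allows the gluing to be checked on classical points. The resulting equivalence relation has a quotient by a reduction to a theorem of Conrad and Temkin (\cite{CT09}).

\subsection{Structure of the article}

Section 2 collects the results we cite and studies the points of $\XX_d^{\et}$. Uniform irreducibility is proved in \S3. The charts are constructed in \S4 and glued in \S5. Components are treated in \S6, and \S7 completes the proof of the theorem. The appendix, \S8, contains the facts we need about quotients of rigid spaces.

\subsection{Notations and conventions}

As in \cite{EG23}, $\Gamma$ is the Galois group of the cyclotomic $\Z_p$-extension of $K$, and $\gamma$ is a generator. Using $K(\mu_{p^\infty})$ instead gives equivalent categories. The field $E$ contains the Galois closure of $K$ and the maximal absolutely unramified subfield of $K(\mu_{p^\infty})$. It has ring of integers $\OO$ and residue field $\F$. The letter $F$ denotes a finite extension of $E$.

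Rigid spaces are adic spaces locally of finite type over $E$, and stacks are taken for the étale topology. A \emph{model} is a $p$-torsionfree $\OO$-algebra $A_0$ topologically of finite type, and we then write $A=A_0[1/p]$. In a geometric point $(C,C^+)$, the field $C/E$ is complete and algebraically closed, and $C^+\subset\OO_C$ is an open valuation subring containing $\OO$. It has \emph{rank one}, and is called a $C$-point, if $C^+=\OO_C$.

We use the following standard facts freely. Smoothness, étaleness and normality can be tested at classical points. Maps from a reduced space to a separated space are determined on $\Eb$-points. A separated étale map which is injective on $\Eb$-points is an open immersion. Finally, if $B$ is of finite type over an affinoid algebra $A$, then
\begin{equation}\label{eq:points}
\begin{gathered}
\text{a $(C,C^+)$-point of $(\Spec B)^{\an}$ is a $(C,C^+)$-point of $\Sp A$}\\
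\text{together with an arbitrary extension $B\rightarrow C$.}
\end{gathered}
\end{equation}

\section{Basic set up}

\subsection{Étale modules}

For a $p$-complete $\OO$-algebra $R$, let $\A_R$ be the ring $\A_{K,R}$ of \cite[\S2.2]{EG23}. It is a finite product of copies of the $p$-adic completion of $R((T))$. The operators $\varphi,\gamma$ are continuous and $R$-linear, $\varphi$ permutes the factors transitively, and $\varphi(T)\equiv T^p$ mod $p$. An \emph{étale module over $R$} is a projective étale $(\varphi,\Gamma)$-module over $\A_R$ of constant rank. Its underlying $\varphi$-module is a direct summand of a free étale $\varphi$-module (\cite[Lem. 3.9]{Por22}).

Every element of an étale $\varphi$-module is uniquely of the form $v=\sum_{i=0}^{p-1}T^i\varphi(v_i)$, and we set $\psi(v)=v_0$. A $\varphi$-stable direct summand $D'$ of constant rank is again étale, because $\varphi^*D'\rightarrow D'$ is a split injection between projective modules of equal rank.

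\begin{thm}[\cite{EG23}]\label{thm:EG}
i. The stack $\X_d$ of rank $d$ étale modules is a Noetherian formal algebraic stack, and $\X_{d,\mathrm{red}}$ is of finite type over $\F$. Each of its geometric irreducible components contains a successive extension of characters.

ii. $\X_1=[(\Spf\OO[[\OO_K^{\times}]]\times\widehat{\mathbf{G}}_m)/\widehat{\mathbf{G}}_m]$ for the trivial action, compatibly with class field theory.

iii. Over a finite type $\OO/p$-algebra, Herr complexes are perfect.

iv. Whether an action of $\gamma$ extends continuously to $\Gamma$ can be tested modulo $p$.
\end{thm}

Over rings finite over $\OO$, we identify étale modules with Galois representations by Fontaine's equivalence.

\begin{thm}[\cite{BIP23}]\label{thm:BIP}
Let $\bar\rho$ be a $d$-dimensional mod $p$ representation of $G_K$.

i. The ring $R_{\bar\rho}^{\square}[1/p]$ is normal of pure dimension $d^2+d^2n$, and its absolutely irreducible locus is dense.

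ii. For each character $\chi$ of $\mu_{p^\infty}(K)$, the quotient $R_{\bar\rho}^{\square,\chi}$ on which the determinant restricts to $\chi$ is an $\OO$-flat normal domain.

iii. The space $X_d^{\ps}$ is normal of pure dimension $1+d^2n$.
\end{thm}

\subsection{The Herr complex}

For étale modules $D,D'$ we write the Herr complex $\CC=\CC(D,D')$ of $D^{\vee}\otimes D'$ as follows. The term $\CC^0$ consists of linear maps $D\rightarrow D'$, the term $\CC^1$ of pairs $(\alpha,\beta)$ of a $\varphi$-semilinear and a $\gamma$-semilinear map, and $\CC^2$ of $\varphi\gamma$-semilinear maps. The differentials are
\[
\partial f=([\varphi,f],[\gamma,f]),\qquad\partial(\alpha,\beta)=[\varphi,\beta]+[\alpha,\gamma].
\]
Then $H^0$ is the group of morphisms and $H^1$ is the group of extensions.

\begin{lem}\label{lem:Herr}
Let $D,D'$ be étale modules over a model $A_0$.

i. For each $A_0/p$-algebra $R$, the map $\CC\otimes_{A_0}R\rightarrow\CC(D_R,D'_R)$ is a quasi-isomorphism.

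ii. There is a quasi-isomorphism $P\rightarrow\CC$ from a complex of finite projective $A_0$-modules in degrees $[0,2]$. The complex $P\otimes R$ computes $\CC(D_R,D'_R)$ if $R$ is $p$-complete and $p$-torsionfree, or is the reduction of such a ring mod $p^k$, or is killed by $p$.
\end{lem}

\begin{proof}
$i$. Since $\CC$ is the fiber of $\gamma-1$ on the complex given by $\varphi-1$, it suffices to treat the latter, and we may assume the $\varphi$-module is free. For $j$ large, $\varphi-1$ is bijective on the vectors with coordinates in $T^jR[[T]]$, for all $R$. The quotient by these vectors is a free $R$-module whose formation commutes with base change.

$ii$. The terms of $\CC$ are $p$-complete and flat. Its cohomology is finitely generated mod $p$ by Theorem \ref{thm:EG}, hence finitely generated. As $A_0$ is Noetherian, $P$ exists. A map of complexes of $p$-complete, $p$-torsionfree modules is a quasi-isomorphism if it is one mod $p$, so the rest follows from $i$.
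\end{proof}

\subsection{Geometric fibers}

An \emph{étale module over $C$} is an étale module over $\OO_C$ up to isogeny. Since $\A_{C^+}[1/p]=\A_{\OO_C}[1/p]$, it makes sense to ask whether it has a \emph{$C^+$-lattice}, that is, whether it comes from an étale module over $C^+$.

\begin{lem}\label{lem:abelian}
Let $f:D\rightarrow D'$ be a morphism of étale modules over $C^+$. Then $\ker f$ and $D'\cap f(D)[1/p]$ are direct summands of constant rank of the underlying modules.
\end{lem}

\begin{proof}
\textbf{Claim.} A nonzero $\varphi$-fixed vector $v$ in a projective étale $\varphi$-module over $\A_{C^+}$ is of the form $av'$, with $a\in C^+$ and $v'$ unimodular.

We may assume that the module is free and that $v\not\equiv0$ mod $p$. Let $h$ bound the poles of the matrix of $\varphi$ mod $p$. Over any quotient of $C^+/p$, a fixed vector vanishing to order greater than $h$ is zero. So the ideal of $C^+/p$ generated by the coefficients of $v$ is generated by finitely many of them, hence by one coefficient $a$. Then $a$ divides $p$, and $v'=v/a$ is integral and has a unit coefficient.

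Let $J\subset\A_{C^+}/p$ be generated by the coordinates of $v'$. It is also generated by their images under $\varphi$, so it is stable under $\varphi$ and $\psi$. It contains an element $g$ whose constant coefficient is a unit in some factor. For $j$ large, $\psi^j(g)$ has no pole, and so is a unit in some factor. As $\varphi$ permutes the factors transitively, $J$ is the unit ideal. This proves the claim.

Apply the claim to the last nonzero exterior power $\wedge^ef=av'$. Then $f[1/p]$ has constant rank $e$. The map $v'$ is unimodular and its $2\times2$ minors vanish, so its image is a line subbundle of $\wedge^eD'$. This line satisfies the Plücker relations, since it does after inverting $p$. It thus defines a direct summand of $D'$, which must be $D'\cap f(D)[1/p]$. For the kernel, apply this to the dual of $f$.
\end{proof}

It follows that étale modules over $C$ form an abelian category in which all objects have finite length. It also follows that if $D$ has a $C^+$-lattice, so does each direct summand of $D$.

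\subsection{The étale locus}

By \cite[Thm. 6.2]{Por22}, an étale module $D$ over a model $A_0$ descends uniquely to the overconvergent subring of $\A_{A_0}$. It thus gives a $(\varphi,\Gamma)$-module $D_{\rig}$ over the Robba ring with coefficients in $A$, compatibly with base change. We define $\XX_d^{\et}\subset\XX_d$ as the substack of families which are étale locally of this form.

For two families over the Robba ring, the functor of morphisms is the kernel of a map of vector bundles (\cite[Thms. 4.4.3, 4.4.5]{KPX14}). So fiber products of rigid spaces over $\XX_d$ are rigid spaces, separated over the product. The map
\[
\Hom(D,D')[1/p]\rightarrow\Hom(D_{\rig},D'_{\rig})
\]
is bijective. Indeed, both sides are such kernels, so their completions at a maximal ideal are limits of their values on finite $E$-algebras, where the statement is classical.

Call $S\rightarrow\XX_d$ \emph{versal} if it is formally smooth at all classical points. All its base changes are then smooth. So its image is an open substack, over which it has sections étale locally by Corollary \ref{cor:sections}.

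Fix a smooth cover $\Spf R_d\rightarrow\X_d$, where $R_d$ is Noetherian and adic with largest ideal of definition $I$, and let $\UU_d$ be its rigid generic fiber. Since $C^+/p$ is strictly henselian, smoothness shows that every étale module over $C^+$ is the fiber $D_u$ at some $u:R_d\rightarrow C^+$. It also shows that a module congruent to $D_u$ mod $p^j$ is the fiber at a point congruent to $u$ mod $p^j$.

The map $\UU_d\rightarrow\XX_d$ is versal. Indeed, an infinitesimal deformation of a classical point is again a Galois representation, since extensions of étale modules are étale (\cite{Ked08}). It has a lattice lifting the given one over a large enough nilpotent thickening of the model, and one applies smoothness. Hence $\XX_d^{\et}$ is open, it is the image of $\UU_d$, and its geometric points are as described in the introduction.

\begin{lem}\label{lem:limit}
Let $D$ be a geometric point of $\XX_d^{\et}$ such that $D^{\sss}$ has a $C^+$-lattice. An open substack containing $D^{\sss}$ contains $D$, and any morphism from it to a rigid space takes the same value at both points.
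\end{lem}

\begin{proof}
The constituents of $D$ have $C^+$-lattices. By Lemma \ref{lem:abelian} and induction, a composition series of $D$ comes from a filtration of a $C^+$-lattice by direct summands. Split the filtration on underlying modules and rescale the pieces by powers of $p$. For each $j$ this gives a lattice of $D$ congruent mod $p^j$ to the associated graded. We obtain points $u_j\equiv u$ mod $p^j$ of $\UU_d(C,C^+)$ with fibers $D$ and $D^{\sss}$ respectively. Every affinoid neighborhood of $u$ contains $u_j$ for $j$ large, and the values of functions at $u_j$ converge to their values at $u$. Both claims follow.
\end{proof}

\begin{lem}\label{lem:irred}
Irreducibility over $C$ is preserved by extension of $C$. If all classical fibers of a family $S\rightarrow\XX_d^{\et}$ are absolutely irreducible, then all geometric fibers are irreducible.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Herr}, the locus in $\coprod_{0<e<d}\UU_e\times S$ where $\Hom(D_u,D_s)\neq0$ is Zariski closed. The module at $s\in S(C)$ is reducible exactly when the fiber of this locus over $s$ has a $C$-point, that is, is nonempty. This is unchanged by extending $C$. If the locus is nonempty, it has a classical point.
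\end{proof}

\section{Uniform irreducibility}

Let $D_1,\dots,D_r$ be étale modules of ranks $d_i$ over a model $A_0$. For a classical point $u:A_0\rightarrow\OO_F$, let $\T_i=\T_{i,u}$ be the $\OO_F$-representation of $G_K$ attached to $D_i$. This section is devoted to the following theorem and its first order refinement.

\begin{thm}\label{thm:Burnside}
Let $x$ be a point of $\Sp A$ at which the geometric fibers of the $D_i$ are irreducible and pairwise nonisomorphic. There are a rational neighborhood $U$ of $x$ and an integer $c$ such that, at all classical points of $U$, the cokernel of
\[
\rho_0:\OO_F[G_K]\rightarrow\textstyle\prod_i\End_{\OO_F}(\T_i)
\]
is killed by $p^c$.
\end{thm}

\subsection{Bounding submodules}

Let $\mathcal{F}$ be a free étale $\varphi$-module over $\A_{A_0}$, with a fixed basis. For $v$ in a base change of $\mathcal{F}$, let $\pol_k(v)\geq0$ be the largest order of a pole of a coordinate of $v$ mod $p^k$.

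\begin{lem}\label{lem:poles}
There are constants $b_1,b_2,\dots$, depending only on $\mathcal{F}$, with the following property. Let $R=\OO_F/p^l$ be an $A_0$-algebra and $D'\subset\mathcal{F}_R$ a $\varphi$-stable direct summand of rank $e$. Then there are $v_1,\dots,v_e\in D'$ such that $\pol_k(v_i)\leq b_k$ for $k\leq l$, and the constant coefficient of $v_1\wedge\dots\wedge v_e$ is unimodular.
\end{lem}

\begin{proof}
There are constants $h,h_k$, independent of $R$, with
\[
\pol_1(\varphi v)\leq p\pol_1(v)+h,\qquad\pol_k(\psi v)\leq\pol_k(v)/p+h_k .
\]
The first bound is clear. For the second, $\varphi(T^{p^k})\equiv T^{p^{k+1}}$ mod $p^k$, so $\psi(T^{p^{k+1}}v)\equiv T^{p^k}\psi(v)$. This reduces the bound to finitely many vectors defined over $A_0$.

Let a bar denote reduction to the residue field of $R$. The elements of $\overline{D}{}'$ without poles form a saturated submodule of the power series vectors. Let $\bar v_1,\dots,\bar v_e$ be a basis of it, so that $\bar v_1\wedge\dots\wedge\bar v_e$ has unimodular constant coefficient. Lifting this basis, we find $m$, depending on $D'$, such that each element of $\overline{D}{}'$ with pole of order at most $t$ has a lift in $D'$ with $\pol_l\leq t+m$.

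Take $j$ with $p^j\geq m$. The pole of $\varphi^j(\bar v_i)$ has order at most $hp^j$. Lift it to $w_i\in D'$ with $\pol_l(w_i)\leq(h+1)p^j$. Then $v_i=\psi^j(w_i)$ lies in $D'$, lifts $\bar v_i$, and satisfies $\pol_k(v_i)\leq h+1+2h_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Burnside}}

Suppose the theorem fails. For each pair $\nu=(U,c)$ choose a counterexample $u_\nu:A_0\rightarrow\OO_{\Eb}$, and choose an ultrafilter on the pairs along which $U$ shrinks and $c$ tends to infinity. Let $C^+$ be the quotient of the ultrapower of $\OO_{\Eb}$ by the elements divisible by all powers of $p$. It is a valuation ring with algebraically closed fraction field $C$, and it is $p$-complete by a diagonal argument.

The $u_\nu$ define a point $A_0\rightarrow C^+$ which lies in every rational neighborhood of $x$. It is therefore a generalization of $x$, and the $D_{i,C}$ are irreducible and pairwise nonisomorphic.

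Choose bases of the $\T_{i,u_\nu}$. The ultraproduct of the images of $\rho_0$ spans a subalgebra of $\prod M_{d_i}(C)$. It is proper: otherwise $\sum d_i^2$ of its elements would have a determinant dividing some $p^c$, and $p^c$ would kill almost all the cokernels. By Burnside's theorem, either two of the modules $C^{d_i}$ over this subalgebra are isomorphic, or one is reducible.

In the first case we get, for some $i\neq j$, primitive elements of $\Hom(\T_{j,u_\nu},\T_{i,u_\nu})$ which are equivariant mod $p^{l_\nu}$, with $l_\nu\rightarrow\infty$. By Lemma \ref{lem:Herr} they give primitive elements of $P^0\otimes_{u_\nu}\OO_{\Eb}$ which are cocycles mod $p^{l_\nu}$. Their limit is a nonzero morphism $D_{j,C}\rightarrow D_{i,C}$, a contradiction.

In the second case we get direct summands of $\T_{i,u_\nu}$, of a fixed rank $0<e<d_i$, which are $G_K$-stable mod $p^{l_\nu}$, with $l_\nu\rightarrow\infty$. They correspond to $(\varphi,\gamma)$-stable direct summands of $D_{i,u_\nu}/p^{l_\nu}$. Write $D_i$ as a summand of a free $\varphi$-module $\mathcal{F}$, and let $v_{1,\nu},\dots,v_{e,\nu}$ be given by Lemma \ref{lem:poles}. As the poles mod $p^k$ are bounded for each $k$, the coefficientwise limits $v_1,\dots,v_e$ lie in $\mathcal{F}_{C^+}$.

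For series with bounded poles mod $p^k$, each coefficient of a product, or of an image under $\varphi$ or $\gamma$, is given by a fixed finite formula. Hence identities pass to the limit. Thus the $v_j$ lie in $D_{i,C^+}$, and $\omega=v_1\wedge\dots\wedge v_e$ satisfies
\[
\varphi(v_j)\wedge\omega=\gamma(v_j)\wedge\omega=0 .
\]
The constant coefficient of $\omega$ is unimodular. An element of $(\OO_C/p)((T))$ with nonzero reduction modulo $\mathfrak{m}_C$ is a unit, so $\omega$ is unimodular over $\A_{\OO_C}$. The $v_j$ therefore span a $(\varphi,\gamma)$-stable direct summand of rank $e$. This contradicts the irreducibility of $D_{i,C}$. \qed

\subsection{First order deformations}

We call $(A_0;D_1,\dots,D_r)$ a \emph{simple system} if $U=\Sp A$ is smooth and connected, all the modules $H^k(\CC(D_j,D_i))[1/p]$ are free over $A$, and the conclusion of Theorem \ref{thm:Burnside} holds on all of $U$. The complexes $P[1/p]$ are then split, so their cohomology commutes with base change.

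\begin{cor}\label{cor:system}
Any finite family of pairwise nonisomorphic irreducible étale modules over $C$ with $C^+$-lattices is the fiber of a simple system at a $(C,C^+)$-point.
\end{cor}

\begin{proof}
The family is the fiber at a point $x$ of an affinoid in $\prod\UU_{d_i}$. Replace the affinoid by the reduced Zariski closure of $x$. Smoothness and freeness then hold on a dense Zariski open set, which contains $x$. Shrink to a rational neighborhood and apply Theorem \ref{thm:Burnside}.
\end{proof}

Fix a simple system, and fix cocycles $\mu_a\in\CC^1(D_j,D_i)$ giving a basis of $H^1[1/p]$. We regard the indices as the arrows $a:j\rightarrow i$ of a quiver $Q$. At a classical point, $\mu_a$ gives an extension of $\T_j$ by $\T_i$, described by a derivation $\xi_a:\OO_F[G_K]\rightarrow\Hom(\T_j,\T_i)$.

\begin{prop}\label{prop:first}
There is an integer $c_1$ such that, for all classical points and all choices of the $\xi_a$, the cokernel of
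\[
(\rho_0,(\xi_a)):\OO_F[G_K]\rightarrow\prod_i\End(\T_i)\oplus\bigoplus_{a:j\rightarrow i}\Hom(\T_j,\T_i)
\]
is killed by $p^{c_1}$.
\end{prop}

\begin{proof}
Let $\EE_0=\prod\End(\T_i)$, and let $\mathcal{A}\supset p^c\EE_0$ be the image of $\rho_0$. Since $P[1/p]$ is split, there are linear forms $\ell_a:P^1\rightarrow A_0$ which kill coboundaries and satisfy $\ell_a(\mu_{a'})=p^{c'}\delta_{aa'}$ for some $c'$. Put $k=2c+c'+1$.

The image of $\ker\rho_0$ under $(\xi_a)$ is an $\mathcal{A}$-bimodule. It contains $p^{2c}$ times the $\EE_0$-bimodule it generates, and the latter has the form $\bigoplus\Hom(\T_j,\T_i)\otimes L_{ij}$ with $L_{ij}\subset\bigoplus_{a:j\rightarrow i}\OO_F$. It suffices to show that $p^k$ kills each quotient by $L_{ij}$, for then $c_1=3c+k$ works.

If not, there is a primitive vector $(\lambda_a)_{a:j\rightarrow i}$ such that $\xi=\sum\lambda_a\xi_a$ mod $p^k$ factors through $\mathcal{A}$. Multiplying a separability idempotent of $\EE_0$ by $p^{2c}$ gives an element $\sum x_s\otimes y_s$ of $\mathcal{A}\otimes\mathcal{A}$ with $\sum x_sy_s=p^{2c}$ and $\sum gx_s\otimes y_s=\sum x_s\otimes y_sg$ for $g\in\mathcal{A}$. Then $f=\sum x_s\xi(y_s)$ satisfies $gf-fg=p^{2c}\xi(g)$ mod $p^k$. So the class of $p^{2c}\sum\lambda_a\mu_a$ vanishes mod $p^k$. Applying $\ell_a$ shows that $p^k$ divides every $p^{2c+c'}\lambda_a$, which is impossible.
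\end{proof}

\section{Quiver charts}

Fix a simple system and integers $m_i\geq1$ with $\sum m_id_i=d$. In this section we attach to them a quotient stack mapping to $\XX_d^{\et}$, and we study it first at classical points and then at all points.

\subsection{The construction}

Choose cochains $\eta_b\in\CC^2(D_j,D_i)$ giving bases of the modules $H^2[1/p]$, and $c_0\geq1$ with $p^{c_0}\CC^2\subset\partial\CC^1+\sum A_0\eta_b$. Take the cocycles $\mu_a$ in $p^{c_0}\CC^1$. By induction on length, for each path $w:j\rightarrow i$ of length at least $2$ we can choose $\mu_w=(\alpha_w,\beta_w)\in p^{c_0}\CC^1(D_j,D_i)$ and $t_{b,w}\in A_0$ with
\begin{equation}\label{eq:MC}
\partial\mu_w+\sum_{w=w'w''}(\alpha_{w'}\beta_{w''}-\beta_{w'}\alpha_{w''})=\sum_bt_{b,w}\eta_b,
\end{equation}
because the sum on the left lies in $p^{2c_0}\CC^2$.

Let $R$ be a $p$-complete $A_0$-algebra. Let $V=\bigoplus V_i$ be an $R$-module, either finite projective or of finite cardinality, with maps $Y_a:V_j\rightarrow V_i$. Suppose that the products $Y_w$ tend to zero with the length of $w$, and that
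\begin{equation}\label{eq:rel}
\textstyle\sum_wt_{b,w}Y_w=0\quad\text{for all }b.
\end{equation}
On $D(V)=\bigoplus D_{i,R}\otimes_RV_i$, set
\[
\varphi_V=\varphi\otimes1+\sum_w\alpha_w\otimes Y_w,\qquad\gamma_V=\gamma\otimes1+\sum_w\beta_w\otimes Y_w .
\]
These commute by \eqref{eq:MC} and \eqref{eq:rel}. Modulo $p$ they are $\varphi\otimes1$ and $\gamma\otimes1$, so $D(V)$ is étale and the action of $\Gamma$ is continuous. The functor $V\mapsto D(V)$ is exact.

Fix $N>c_1$, with $c_1\geq0$ as in Proposition \ref{prop:first}. Let $\OO[X]$ be the polynomial ring in the entries of matrices $X_a$ of size $m_i\times m_j$, with its action of $H=\prod\GL_{m_i}$. By \cite{Ses77}, the ring $\OO[X]^H$ is of finite type, and the algebra generated over it by the $X_a$ and the vertex idempotents $e_i$ is a finite module. Define
\[
B=\big((A_0\widehat{\otimes}_{\OO}\OO[X]^H)[1/p]\otimes_{\OO[X]^H}\OO[X]\big)\big/\big(\text{relations \eqref{eq:rel} for }Y_a=p^NX_a\big).
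\]
Then $B^H$ is a quotient of $(A_0\widehat{\otimes}\OO[X]^H)[1/p]$. Let $Z_0\subset B^H$ be the image of $A_0\widehat{\otimes}\OO[X]^H$. Let $\Lambda$ be the $Z_0$-algebra of matrices over $B$ generated by the $e_i$ and $X_a$. It is finite over $Z_0$, and its trace takes values in $Z_0$. We call
\[
W=(\Spec B)^{\an}\rightarrow Z=\Sp B^H\rightarrow U
\]
a \emph{chart}. The space $W$ is cut out by \eqref{eq:rel} in an open subset of a vector bundle over $U$. Since $\Lambda$ is finite, the tautological representation $V$ has a $\Lambda$-stable lattice on each affinoid of $W$, which becomes locally free after an admissible blow-up. The modules $D(V)_{\rig}$ glue to a morphism
\[
[W/H]\rightarrow\XX_d^{\et}.
\]
Its restriction to the zero section $U\rightarrow W$ is $\bigoplus D_i^{m_i}$.

We recall from invariant theory (\cite{LP90}) that $E[X]^H$ is generated by traces of cycles, and that two points lie in the same fiber of $W\rightarrow Z$ exactly when they lie over the same point of $U$ and have isomorphic semisimplifications. Over the Zariski open set $Z^s$ of absolutely simple representations, $W$ is a torsor under $H/\Gm$.

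\subsection{Classical points}

Let $\T(V)$ be the Galois representation attached to $D(V)$. Let $\Omega$ be a profinite $A_0$-algebra with idempotents $e_i$ and elements $Y_a$ as above, whose radical has finite index. Then $\T$ is an exact functor on finite $\Omega$-modules. So it is given by tensoring with a finitely generated projective right $\Omega$-module $\T(\Omega)$, which carries a commuting continuous action of $G_K$. We use this twice.

First, let $\Omega$ be the completion of $\Lambda$ at a maximal ideal of $Z_0$. Composing the trace of $G_K$ on $\T(\Omega)$ with the trace of $\Lambda$ gives a pseudocharacter over the completion of $Z_0$. We obtain a morphism
\[
\tau:Z^{\natural}\rightarrow X_d^{\ps}
\]
on the union $Z^{\natural}\subset Z$ of the residue tubes, an open set containing all classical points. Over $Z^{\natural}$, the family on $W$ is a family of Galois representations with trace $\tau$.

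Second, fix $u:A_0\rightarrow\OO_F$, and let $\Omega$ be the quotient of the formal path algebra of $Q$ over $\OO_F$ by the closed ideal of the relations. Let $J$ be the ideal of arrows. Reducing mod $J$ shows that $\T(\Omega)\cong\bigoplus\T_i\otimes e_i\Omega$. So we get a homomorphism
\[
\rho:\OO_F[G_K]\rightarrow\EE(\Omega):=\textstyle\bigoplus_{i,j}\Hom(\T_j,\T_i)\otimes e_i\Omega e_j .
\]
The relations lie in $J^2$, and $\rho$ mod $J^2$ is the map of Proposition \ref{prop:first}. Let $\Pi\subset\Lambda\otimes_{A_0}F$ be the image of the $p$-adically completed path algebra under $a\mapsto X_a$. The map $\Omega\rightarrow\Pi$ given by $Y_a\mapsto p^NX_a$ sends $J^2$ into $p^{2N}\Pi$.

\begin{lem}\label{lem:dense}
The image of $F[G_K]$ in $\EE(\Pi)[1/p]$ is $p$-adically dense.
\end{lem}

\begin{proof}
Let $\mathcal{A}$ be the intersection of this image with $\EE(\Pi)$. Let $\epsilon$ denote a matrix unit of the appropriate $\Hom(\T_j,\T_i)$. By Proposition \ref{prop:first}, the image contains elements congruent modulo $p^{2N}\EE(\Pi)$ to $p^{c_1}\epsilon\otimes e_i$ and to $p^{c_1+N}\epsilon\otimes X_a$. Since $N>c_1$, the ring $\mathcal{A}$ contains elements congruent mod $p$ to $\epsilon\otimes e_i$ and $\epsilon\otimes X_a$. These generate $\EE(\Pi)/p$, so $\EE(\Pi)=\mathcal{A}+p\EE(\Pi)$. Now iterate.
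\end{proof}

\begin{prop}\label{prop:classical}
i. Let $u\in U(F)$, and let $V,V'$ be points of the fiber $W_u$ with values in a finite $F$-algebra. Then $\Hom_Q(V,V')=\Hom_{G_K}(\T(V),\T(V'))$, and $\T$ induces a bijection on subobjects.

ii. The map $W\rightarrow\XX_d\times U$ is formally smooth at all classical points.

iii. The map $Z^{\natural}\rightarrow X_d^{\ps}\times U$ is an open immersion. The spaces $W$ and $Z$ are normal, $Z^s$ is dense in $Z$, and its preimage is dense in $W$.

iv. Let $z\in Z(\Eb)$. Every representation of $G_K$ with trace $\tau(z)$ occurs at a point of $W$ above $z$.
\end{prop}

\begin{proof}
$i$. The group $G_K$ acts on $\T(V)=\bigoplus\T_i\otimes V_i$ through $\EE(\Pi)$. Apply Lemma \ref{lem:dense} and Morita equivalence.

$ii$. Let $w\in W(F)$ lie over $u$, and let $R^{\square}$ be the framed deformation ring of the $F$-representation at $w$. Choose a basis of the Galois family near $w$ and let $\GL_d$ conjugate it. This gives a local homomorphism
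\[
R^{\square}\widehat{\otimes}\widehat{\OO}_{U,u}\rightarrow\widehat{\OO}_{W\times\GL_d,(w,1)} .
\]
The source is a normal domain of dimension $d^2+d^2n+\dim U$, by Theorem \ref{thm:BIP}. A tangent vector to the closed fiber is a first order deformation $V'$ of $V$ over $u$, together with a trivialization of the deformation $\T(V')$. By $i$, it is determined by an element of $\mathrm{Lie}\,H$. So the target is a quotient of a power series ring in $\dim H$ variables over the source.

On the other hand, the Euler characteristic formula gives $h^1_{ij}-h^2_{ij}=\delta_{ij}+nd_id_j$ for the ranks of the cohomology of $\CC(D_j,D_i)$. Counting variables and equations,
\[
\dim_wW\geq\dim U+\textstyle\sum_{i,j}(h_{ij}^1-h_{ij}^2)m_im_j=\dim U+\dim H+d^2n .
\]
Hence the target is the whole power series ring, and this inequality is an equality.

$iii$. By $ii$ and Theorem \ref{thm:BIP}, $W$ is normal and its irreducible points are dense. By $i$, these are the points above $Z^s$. As $W\rightarrow Z$ is surjective, $Z^s$ is dense, and $Z$ has pure dimension $\dim U+d^2n+1$.

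By Lemma \ref{lem:dense}, the trace of each cycle is a limit in $\OO(Z_u)$ of linear combinations of the values of $\tau$. These traces generate $\OO(Z_u)$ topologically. So the map in question is unramified and injective on $\Eb$-points. Its target is normal of the same pure dimension, so it is étale, and hence an open immersion.

$iv$. Let $z$ lie over $u$, and take a semisimple $V$ above $z$. By $i$, $\T(V)$ is semisimple, so it is the semisimplification of the given representation. By $ii$ the image of $W_u$ is open, so by Lemma \ref{lem:limit} the given representation occurs at a point of $W_u$, which we may take to be classical. This point lies above $z$ by $iii$.
\end{proof}

\subsection{Algebraicity of isomorphisms}

Let $W'\rightarrow Z'$ be a second chart, and denote its data by primes. The space $W\times W'$ is the analytification of an affine scheme $\mathsf{W}$ of finite type over $\OO(Z\times Z')$.

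\begin{prop}\label{prop:algebraic}
There is a constructible subset $\Sigma\subset\mathsf{W}$ such that, for every $C$, a $C$-point $(V,V')$ of $W\times W'$ lies over $\Sigma$ if and only if $D(V)\cong D'(V')$.
\end{prop}

\begin{proof}
Let $S_0=Z_0\widehat{\otimes}Z_0'$ and $\Theta=\Lambda'\widehat{\otimes}_{\OO}\Lambda^{\mathrm{op}}$. This is a finite, $p$-torsionfree $S_0$-algebra, which acts on the vector bundle $\mathcal{N}$ of all linear maps $V\rightarrow V'$ on $\mathsf{W}$. The formulas for the differentials of $\CC(D(V),D'(V'))$ are $p$-adically convergent series with coefficients in $\Theta$. They define a complex of right $\Theta$-modules
\[
\mathcal{K}^k=\textstyle\bigoplus_{i,j}\CC^k(D_{j,S_0},D'_{i,S_0})\otimes_{S_0}(e_i'\otimes e_j)\Theta .
\]
Its terms are $p$-complete and flat. Modulo $p$, its differentials are those of the complexes $\CC(D_{j,S_0},D'_{i,S_0})$, so its cohomology mod $p$ is finitely generated. As in Lemma \ref{lem:Herr}, there is a quasi-isomorphism $P\rightarrow\mathcal{K}$ from a complex of finite projective $\Theta$-modules in degrees $[0,2]$.

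At a $C$-point choose stable $\OO_C$-lattices $V_0,V_0'$. The natural map
\[
P\otimes_{\Theta}\Hom_{\OO_C}(V_0,V_0')\rightarrow\CC(D(V_0),D'(V_0'))
\]
is a quasi-isomorphism, because it is one mod $p$ by Lemma \ref{lem:Herr}.$i$. Let $\mathsf{H}\rightarrow\mathsf{W}$ be the scheme-theoretic kernel of the map of vector bundles $P^0\otimes_\Theta\mathcal{N}\rightarrow P^1\otimes_\Theta\mathcal{N}$. Its fiber at $(V,V')$ is then $\Hom(D(V),D'(V'))$.

The map $P^0\rightarrow\mathcal{K}^0$ gives a universal morphism $f$ between projective modules over $\A_{S_0}\otimes_{S_0}\OO(\mathsf{H})$. Embed the line containing $\det f$ as a summand of a free module. The Laurent coefficients of the coordinates of $\det f$ are regular functions on $\mathsf{H}$. By Lemma \ref{lem:abelian}, a morphism over $C$ is an isomorphism exactly when its determinant is nonzero. So the isomorphisms are the points of the open subscheme where one of these functions does not vanish. Its image $\Sigma$ is constructible by Chevalley's theorem.
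\end{proof}

\section{Gluing the charts}

In this section $\XX_d^{\circ}$ denotes the union of the images of all charts. It is open by Proposition \ref{prop:classical}.$ii$. By Corollary \ref{cor:system} and Lemma \ref{lem:limit}, it contains every geometric point whose semisimplification has a $C^+$-lattice, and in particular all rank one points and all irreducible points. We shall see in \S7 that it contains no other points.

\subsection{The construction of $\M_d$}

\begin{lem}\label{lem:relation}
For two charts, the pairs $(z,z')$ of $\Eb$-points with $\tau(z)=\tau(z')$ are the points of a reduced Zariski closed subspace $\mathcal{R}\subset Z\times Z'$. It is smooth over both factors.
\end{lem}

\begin{proof}
The image of $\Sigma$ in $\Spec\OO(Z\times Z')$ is constructible, and by Proposition \ref{prop:classical}.$iv$ its closed points are the given pairs. Every classical point of its Zariski closure is a $p$-adic limit of such pairs, hence is one, by continuity of $\tau$. So the image is closed. Over $Z^{\natural}\times Z'^{\natural}$ it agrees with $Z^{\natural}\times_{X_d^{\ps}}Z'^{\natural}$, since both are reduced and they have the same classical points. Smoothness follows from that of $\tau$.
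\end{proof}

These subspaces form an equivalence relation on the disjoint union of all the $Z$, as one checks on classical points. By Proposition \ref{prop:quotient}, the quotient is a separated rigid space $\M_d$.

The image of the union of the $Z^{\natural}$ is an open subspace of $\M_d$ containing all classical points. The map $\tau$ identifies it with an open subspace of $X_d^{\ps}$, since both are the quotient by the same relation. Hence $\M_d$ is normal of pure dimension $1+d^2n$, and each map $Z\rightarrow\M_d\times U$ is étale.

The two maps from $W\times_{\XX_d}W'$ to $\M_d$ agree on classical points, and this space is reduced. So the maps $W\rightarrow Z\rightarrow\M_d$ descend to a morphism $\sigma:\XX_d^{\circ}\rightarrow\M_d$.

\begin{thm}\label{thm:cartesian}
For every chart, $[W/H]\rightarrow\XX_d^{\circ}\times_{\M_d}Z$ is an isomorphism. Consequently, $\sigma$ is a good moduli space.
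\end{thm}

\begin{proof}
Let $S$ be an affinoid mapping to the right hand side, and let $S'$ be the pullback of $W$ to $S$. We must show that $S'\rightarrow S$ is an $H$-torsor. It is smooth, by Proposition \ref{prop:classical}.$ii$ and the étaleness of $Z\rightarrow\M_d\times U$.

We show it is surjective. A geometric point of $S$ lifts to a point $w'$ of some chart $W'$, and gives a point $(z,w')$ of $\mathcal{R}\times_{Z'}W'$. The latter is the analytification of $\Spec(\OO(\mathcal{R})\otimes_{\OO(Z')}B')$. The image of $\Sigma$ in this Jacobson scheme is constructible, and it contains all closed points by Proposition \ref{prop:classical}.$iv$. So it is everything. Thus there is a $C$-point $w$ above $z$ whose module is isomorphic to that of $w'$. By \eqref{eq:points}, $w$ is a $(C,C^+)$-point.

Finally, consider $H\times S'\rightarrow S'\times_SS'$, a map of smooth $S$-spaces. On the fibers over classical points of $S$, it is bijective on points with values in finite algebras, by Proposition \ref{prop:classical}.$i$. So it is an open immersion. To see that it is surjective, it suffices to show that the inclusion $\Hom_Q(V,V')\subset\Hom(D(V),D(V'))$ is an equality at every geometric point of $W\times_UW$. The two dimensions are Zariski constructible functions on each affinoid. They agree at classical points, and hence everywhere.

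For the last claim, pull back along étale local sections of $\coprod Z\rightarrow\M_d$. The formation of $H$-invariants commutes with base change in characteristic zero.
\end{proof}

\begin{cor}\label{cor:points}
The map $\sigma$ identifies $\M_d(C)$ with the set of isomorphism classes of semisimple étale modules of rank $d$ over $C$. The irreducible locus is a $\Gm$-gerbe over a smooth, dense, Zariski open subspace $\M_d^s$.
\end{cor}

\begin{proof}
The map is surjective on $C$-points, and $\sigma(D)=\sigma(D^{\sss})$ by Lemma \ref{lem:limit}. If $\sigma(D)=\sigma(D')$, the theorem shows that both modules come from one fiber of some $W\rightarrow Z$. The two quiver representations have the same semisimplification, so $D^{\sss}\cong D'^{\sss}$ by exactness.

The Zariski open sets $Z^s$ are stable under the equivalence relation by Proposition \ref{prop:classical}.$i$, so they descend to a dense Zariski open set $\M_d^s$, over which $\sigma$ is a $\Gm$-gerbe. The points above it are irreducible by Lemma \ref{lem:irred}, and the other points are reducible by exactness. It is smooth because an absolutely irreducible representation in characteristic zero is not isomorphic to its Tate twist, and so is unobstructed.
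\end{proof}

\subsection{Universality and pseudocharacters}

\begin{prop}\label{prop:universal}
Every morphism $f$ from $\XX_d^{\circ}$ to a separated rigid space factors uniquely through $\sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:limit}, $f$ is constant on the fibers of $\sigma$ on $\Eb$-points. In a chart, let $W_0\subset W$ be the affinoid where the $X_a$ are integral. It surjects onto $Z$, since the representation at any geometric point has a free $\Lambda$-stable $C^+$-lattice. By Lemma \ref{lem:factor}, $f|_{W_0}$ factors through $Z$. Checking on classical points, these factorizations respect $\mathcal{R}$, and the resulting map on $\M_d$ is the unique one inducing $f$.
\end{proof}

\begin{prop}\label{prop:ps}
There is an open immersion $X_d^{\ps}\rightarrow\M_d$ sending the trace of a representation $\rho$ to $\sigma(\rho)$. It is bijective on classical points.
\end{prop}

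\begin{proof}
Let $Y_d$ be the rigid space of continuous homomorphisms $G_K\rightarrow\GL_d(\OO^+)$. It is normal by Theorem \ref{thm:BIP}. By \cite[Prop. 3.6, Thm. 3.8]{WE18}, the universal Cayley--Hamilton algebra is finite over the pseudodeformation ring, and $Y_d$ parametrizes its integral matrix representations compatible with the pseudocharacter. So $Y_d\rightarrow X_d^{\ps}$ is quasicompact, and it is surjective by the lattice argument above. It is smooth over the irreducible locus.

Fontaine's functor gives $Y_d\rightarrow\XX_d^{\et}$. The constituents of a representation over $C^+$ are $(C,C^+)$-points of the irreducible loci of various $Y_e$, and their étale modules are irreducible by Lemma \ref{lem:irred}. So $Y_d$ maps to $\XX_d^{\circ}$. By Lemma \ref{lem:factor}, the map $Y_d\rightarrow\M_d$ factors through $X_d^{\ps}$. On $\Eb$-points the result is inverse to the map induced by $\tau$. It is therefore bijective on $\Eb$-points and a local isomorphism at each of them, hence an open immersion.
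\end{proof}

\section{Connected components}

Fix a character $\chi$ of $\mu_{p^\infty}(K)$, and let $\bar\rho$ be a representation over $\overline{\F}_p$. Any representation over $\Eb$ with residual semisimplification $\bar\rho^{\sss}$ has a lattice reducing to $\bar\rho^{\sss}$. The generic fiber of $R^{\square,\chi}_{\bar\rho^{\sss}}$ is nonempty and connected, by Theorem \ref{thm:BIP} and \cite[Lem. 7.3.5]{dJ95}. So all such representations whose determinant restricts to $\chi$ lie on one connected component of $\M_d$, which we denote by $c_\chi(\bar\rho)$.

\subsection{Varying the residual representation}

\begin{prop}\label{prop:constant}
The function $c_\chi$ is constant on connected components of $\X_{d,\mathrm{red}}$.
\end{prop}

\begin{proof}
It suffices to show it is constant on an irreducible component of $\Spec R_d/I$, with generic point $\eta$. The determinant gives a character $\mu_{p^\infty}(K)\rightarrow R_d^{\times}$. Let $R_d^{\chi}$ be the largest $p$-torsionfree quotient on which it equals $\chi$. By Theorem \ref{thm:BIP}.$ii$ and smoothness, $\Spec R_d^{\chi}$ contains every closed point of $\Spec R_d/I$, and so it contains $\eta$. The local ring of $R_d^\chi$ at $\eta$ has a local map to a discrete valuation ring of characteristic zero. This gives a point $y:R_d^{\chi}\rightarrow\OO_C$ of $\UU_d$ which reduces to $\eta$.

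Being of rank one, $y$ has an affinoid neighborhood mapping to $\XX_d^{\circ}$. The preimage of $\M_d^s$ in it is Zariski open, and it is dense by versality and Theorem \ref{thm:BIP}.$i$. So after a small $p$-adic perturbation we may assume that $y$ is irreducible.

Let $s$ be a closed point of the closure of $\eta$. Choose a valuation ring of the residue field of $C$ centered at $s$, and let $C^+\subset\OO_C$ be its preimage. Then $y$ takes values in $C^+$. The resulting $(C,C^+)$-point is irreducible, so it has a connected affinoid neighborhood $\Sp A$ mapping to $\XX_d^{\circ}$. For a suitable model, $\Spec A_0/p\rightarrow\Spec R_d$ has a nonempty fiber over $s$. A closed point of this fiber lifts to a classical point of $\Sp A$. Hence $c_\chi(s)$ is the component containing $\sigma(y)$, which does not depend on $s$.
\end{proof}

\subsection{A family of rank two}

Let $\F_q$ be the residue field of $K$. By \cite[\S4.1]{Pha23}, étale modules over a finite type $\F$-algebra $R$ are equivalent, by an exact tensor functor compatible with base change and with Galois representations, to étale Lubin--Tate modules over $R((T))$. In this subsection only, $\varphi(T)=T^q$ and $g\in\OO_K^{\times}$ acts by $T\mapsto[g](T)$, for the formal group with $[\pi](T)=\pi T+T^q$. Then $s=T^{q-1}$ satisfies $g(s)/s\in1+s\F_q[[s]]$.

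For a unit $x$, let $N_x$ be the unramified module, with an $\OO_K^\times$-fixed basis $v$ and $\varphi(v)=xv$. Let $\mathcal{L}$ have a basis $e$ with $\varphi(e)=se$ and $g(e)\equiv e$ mod $s$. The vector $T^{-1}e$ is fixed by $\varphi$, and $g$ acts on it by $\bar g^{-1}$. So every mod $p$ character is of the form $N_x\otimes\mathcal{L}^a$, with $a$ well defined mod $q-1$.

\begin{lem}\label{lem:family}
For $1\leq h\leq q-1$ there is a rank two étale module $\mathcal{D}_h$ over $\F[x,(1-x^2)^{-1}]$ which, away from $x=0$, is an extension of $N_x^{-1}\otimes\mathcal{L}^h$ by $N_x$. If $h\geq2$, then $\mathcal{D}_h$ and $\mathcal{D}_{q+1-h}\otimes\mathcal{L}^{h-1}$ have isomorphic fibers at $x=0$.
\end{lem}

\begin{proof}
Set $\varphi(e_1)=s^he_2$ and $\varphi(e_2)=-e_1+xe_2$, and let $\Phi$ be this matrix. For each $g$ we look for a matrix $G\equiv1$ mod $s$ of power series in $s$ with $G=\Phi\varphi(G)g(\Phi)^{-1}$. The right hand side is an affine map preserving such matrices. Its linear part sends matrices divisible by $s^j$ to matrices divisible by $s^{qj-h}$, which raises the order unless $j=1$ and $h=q-1$. In that case it acts on the coefficient of $s$ by an operator of rank one and trace $x^2$. Since $1-x^2$ is invertible, there is a unique solution, and it is continuous in $g$. Uniqueness gives the cocycle relation.

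Where $x$ is invertible, $\lim_jx^{-j}\varphi^j(-e_1+xe_2)$ is the unique lift of $-e_1+xe_2$ mod $s$ on which $\varphi$ acts by $x$. It is fixed by $\OO_K^{\times}$ and spans a copy of $N_x$, while $\det\mathcal{D}_h=\mathcal{L}^h$. At $x=0$ the matrices $G$ are diagonal. In the basis $f_1=-se_2$, $f_2=e_1$ they are still congruent to $1$, and
\[
\varphi(f_1)=s^{h-1}\cdot s^{q+1-h}f_2,\qquad\varphi(f_2)=-s^{h-1}f_1 .
\]
The last claim now follows from uniqueness.
\end{proof}

\begin{thm}\label{thm:components}
The map $\rho\mapsto\det\rho|_{\mu(K)}$ induces a bijection $\pi_0(\M_d)\rightarrow\Hom(\mu(K),E^{\times})$.
\end{thm}

\begin{proof}
This invariant is locally constant in families by Theorem \ref{thm:EG}.$ii$, so it factors through $\M_d$ by Proposition \ref{prop:universal}. Sums of characters show that it is surjective. It remains to see that $c_\chi(\bar\rho)$ depends only on the restriction of $\det\bar\rho$ to $\mu_{q-1}$.

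By Proposition \ref{prop:constant} and Theorem \ref{thm:EG}.$i$, we may take $\bar\rho=\bigoplus N_{x_i}\otimes\mathcal{L}^{a_i}$. By the same proposition, $c_\chi(\bar\rho)$ depends only on the multiset of the $a_i$ mod $q-1$. Lemma \ref{lem:family} connects the pair of exponents $(h,0)$ to $(h-1,1)$ when $2\leq h\leq q-1$, and for $h=1$ these pairs agree up to order. Twisting and adding characters, we may replace any $(a_i,a_j)$ by $(a_i-1,a_j+1)$. So $c_\chi(\bar\rho)$ depends only on $\sum a_i$ mod $q-1$, as required.
\end{proof}

\section{The main theorem}

It remains to identify the substack $\XX_d^{\circ}$ of \S5, and to see that it is the best possible.

\begin{prop}\label{prop:maximal}
Let $\mathcal{Y}\subset\XX_d^{\et}$ be an open substack which contains all rank one points and has a good moduli space. For every $(C,C^+)$-point $D$ of $\mathcal{Y}$, the module $D^{\sss}$ has a $C^+$-lattice.
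\end{prop}

\begin{proof}
Lift the image of $D$ to a $(C,C^+)$-point $z$ of an affinoid $\Sp A$ over which $\mathcal{Y}$ is $[(\Spec B)^{\an}/H]$. The rank one points $D$ and $D^{\sss}$ have the same image by Lemma \ref{lem:limit}. So $D^{\sss}$ is the fiber at a $C$-point of $(\Spec B)^{\an}$ above $z$. By \eqref{eq:points}, this is a $(C,C^+)$-point of a family in $\XX_d^{\et}$.
\end{proof}

\begin{prop}\label{prop:bad}
For $d\geq2$, there is a geometric point of $\XX_d^{\et}$ whose semisimplification has no $C^+$-lattice.
\end{prop}

\begin{proof}
Choose $(C,C^+)$ with an element $\tilde x\in C^+$ which is a unit in $\OO_C$ but not in $C^+$. Let $k_C$ be the residue field of $C$ and $k^+$ the image of $C^+$ in it. The image $x$ of $\tilde x$ is transcendental over $\F$, and $\mathcal{D}_1$ gives an étale module over $k^+$. Over $k_C$ it is an extension of $N_x^{-1}\otimes\mathcal{L}$ by $N_x$.

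Lift these characters to $\OO_C$, using $\tilde x$ and the Teichmüller lift of $\mathcal{L}$. By Tate duality, $H^2(N_x^2\otimes\mathcal{L}^{-1})$ vanishes at all but finitely many closed points of $\Gm$, and hence at the generic point. By Lemma \ref{lem:Herr}, the extension lifts to an extension $D$ over $\OO_C$.

Lift $\Spec k^+\rightarrow\X_2$ to $R_2\rightarrow k^+$. By smoothness, $D$ is the fiber at a map $R_2\rightarrow\OO_C$ with this reduction. Such a map takes values in $C^+$, so $D$ has a $C^+$-lattice. But $N_{\tilde x}$ has none, by Theorem \ref{thm:EG}.$ii$, because $\tilde x$ is not a unit in $C^+$. So by Lemma \ref{lem:abelian}, neither does any module having $N_{\tilde x}$ as a direct summand. The sum of $D$ and $d-2$ trivial characters is the required point.
\end{proof}

\begin{proof}[Proof of the main theorem]
By Theorem \ref{thm:cartesian}, Proposition \ref{prop:maximal} applies to the substack $\XX_d^{\circ}$ of \S5. So its points are exactly those described in (1). The rest of (1) is \S5.1 and Proposition \ref{prop:universal}. Part (2) is Corollary \ref{cor:points}, and (3) is Proposition \ref{prop:ps}. Since $\M_d$ is normal, (4) is Theorem \ref{thm:components}. Finally, (5) follows from Propositions \ref{prop:maximal} and \ref{prop:bad}.
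\end{proof}

\section{Appendix: quotients of rigid spaces}

\subsection{Slices}

\begin{lem}\label{lem:slice}
Let $Y$ be a smooth Zariski closed subspace of a closed unit polydisc over $C$. Suppose $Y$ has a point with coordinates in $C'^+$, for some extension $(C',C'^+)$ with $C'^+\cap C=C^+$. Then there is a point $y\in Y(C)$ with coordinates in $C^+$, and a subset of the coordinates which is étale on $Y$ at $y$ and takes values in $\OO_{\Eb}$ there.
\end{lem}

\begin{proof}
Let $\mathcal{A}$ be the image of $C^+\langle X\rangle$ in $\OO(Y)$ and let $\kappa$ be the residue field of $C^+$. By \cite{FGK11}, $\mathcal{A}$ is $p$-complete and topologically of finite presentation, and finite $\mathcal{A}$-modules have bounded $p$-torsion. We only use that $\mathcal{A}\otimes\kappa\neq0$, and we argue by induction on $\dim Y$.

If $\mathcal{A}\otimes\kappa$ has dimension zero, then $\mathcal{A}/p$ has a nonzero direct factor finite over the henselian ring $C^+/p$. It lifts to a finite flat factor of $\mathcal{A}$. This gives an isolated point of $Y$ with coordinates in $C^+$.

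Otherwise some $X_i$ is nonconstant on a component of $\Spec\mathcal{A}\otimes\kappa$. For almost all $\bar c\in\overline{\F}_p$, the element $X_i-\bar c$ of $\mathcal{A}\otimes\kappa$ is neither a unit nor a zero divisor. In characteristic zero, $X_i$ has finitely many critical values on $Y$. Choose a lift $c\in\OO_{\Eb}$ avoiding them, so that $Y'=Y\cap\{X_i=c\}$ is a transverse intersection.

By the fiberwise criterion, each $\mathcal{A}/(X_i-c,p^k)$ is flat over $C^+/p^k$ at the points of its closed fiber. So an element of $\mathcal{A}/(X_i-c)$ killed by $p^{k-1}$ vanishes at these points. Thus the quotient of this ring by its $p$-power torsion has nonzero closed fiber, and the inductive hypothesis applies to $Y'$.
\end{proof}

The minimal polynomials of the values of these coordinates are equations defined over $E$ which cut $Y$ transversally at $y$. Applying this to a fiber of a smooth morphism recovers a known fact (see also \cite[App. B]{Mik26}).

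\begin{cor}\label{cor:sections}
A smooth morphism of rigid spaces has sections étale locally on its image, which is open.
\end{cor}

\subsection{Equivalence relations}

We use the following case of \cite[Thm. 1.2.2]{CT09}: the quotient of a quasicompact separated rigid space by a free action of a finite group is a separated rigid space. Step 2 below follows the pattern of the reduction to finite groups made there for Berkovich étale relations.

\begin{prop}\label{prop:quotient}
Let $Z$ be a disjoint union of affinoids, and let $\mathcal{R}\subset Z\times Z$ be a Zariski closed equivalence relation with smooth projections. Then the sheaf $M=Z/\mathcal{R}$ is a separated rigid space, $Z\rightarrow M$ is smooth and surjective, and $\mathcal{R}=Z\times_MZ$.
\end{prop}

\begin{proof}
It suffices to show that the image of each point $z$ of $Z$ lies in a representable open subsheaf. The other claims then follow by descent.

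\textbf{Step 1. Reduction to an étale relation.} Let $z$ be a geometric point of an affinoid piece of $Z$. Its orbit in that piece is smooth and Zariski closed over $C$. By Lemma \ref{lem:slice}, there are equations over $E$ which cut it transversally, in dimension zero, at an equivalent $(C,C^+)$-point $z'$. Transversality to the orbits is an open condition. Let $Z'$ be an affinoid neighborhood of $z'$ in the zero locus on which it holds. By the Jacobian criterion, $\mathcal{R}\cap(Z\times Z')\rightarrow Z$ is étale. So the restriction of $\mathcal{R}$ to $Z'$ is étale, and its quotient is open in $M$. We may thus assume that $Z$ is affinoid and $\mathcal{R}$ is étale.

\textbf{Step 2. Reduction to a finite group.} Let $z_0$ be the rank one generalization of $z$. We may replace $Z$ by an affinoid neighborhood of $z_0$ in the sense of Berkovich, since this contains $z$. We may also replace it by a finite étale cover.

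The class of $z_0$ is finite, so we may assume it is $\{z_0\}$. The points of $\mathcal{R}$ above $z_0$ then define a finite étale equivalence relation on the completed residue field $k$ of $z_0$. It has the form $\Spec k\otimes_{k_0}k$ for a subfield $k_0$ of finite index. The Galois closure of $k/k_0$ extends to a finite étale cover of a neighborhood of $z_0$ (\cite[Thm. 3.4.1]{Ber93}). So we may assume that $k/k_0$ is Galois, with group $G$. The points of $\mathcal{R}$ above $z_0$ are then indexed by $G$, compatibly with composition.

Choose disjoint neighborhoods of these points. By compactness, after shrinking $Z$ we have $\mathcal{R}=\coprod_{g\in G}\mathcal{R}_g$. The complement of the diagonal in $\mathcal{R}_1$ is compact and has no point above $z_0$. The same holds for the locus where the composite of $\mathcal{R}_g$ and $\mathcal{R}_h$ lands outside $\mathcal{R}_{gh}$. Shrinking again, we make these sets empty. Then $\mathcal{R}\rightarrow G$ is a morphism of groupoids with trivial kernel. So both projections of each $\mathcal{R}_g$ are étale monomorphisms, that is, open immersions.

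Glue the copies of $Z$ in $Z\times G$ along the $\mathcal{R}_g$. The result is a quasicompact rigid space, and it is separated because the $\mathcal{R}_g$ are closed in $Z\times Z$. The group $G$ acts freely on it with quotient sheaf $Z/\mathcal{R}$, and the theorem of Conrad and Temkin applies.
\end{proof}

\subsection{Factoring morphisms}

\begin{lem}\label{lem:factor}
Let $\pi:Y\rightarrow Z$ be a quasicompact surjective morphism of separated normal rigid spaces, which is smooth over a dense Zariski open set $Z'$ with dense preimage. Let $f$ be a morphism from $Y$ to a separated rigid space which is constant on the fibers of $Y(\Eb)\rightarrow Z(\Eb)$. Then $f$ factors uniquely through $\pi$.
\end{lem}

\begin{proof}
The two pullbacks of $f$ to $(Y\times_ZY)_{\mathrm{red}}$ agree, so $|f|$ factors through $|Z|$. The map $|\pi|$ is a quasicompact, generalizing surjection of locally spectral spaces, hence a quotient map. So, working locally on $Z$, we may assume the target is affinoid. It is then enough to descend a bounded function. It descends over $Z'$ by smooth descent. The result is bounded, so it extends to the normal space $Z$ by the Riemann extension theorem (\cite{Bar76}). Its pullback agrees with the given function on a dense Zariski open set, and hence everywhere.
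\end{proof}

\end{document}
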